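\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[The Choquet--Deny problem for nilpotent groups]{Intrinsic scales and the Choquet--Deny problem for nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
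We study bounded harmonic functions of random walks on simply connected nilpotent Lie groups. The step distribution may be singular and may have arbitrarily heavy tails. We show that the Choquet--Deny theorem, which is known in step at most two, fails on every such group of step at least three. The counterexamples are symmetric and have full support. We also show that a finite logarithmic moment restores the theorem and that no smaller power of the logarithm does. Both proofs use the intrinsic scale defined by the tail of the step distribution.
\end{abstract}

\maketitle

\section{Introduction}

The basic Liouville theorem for convolution equations is due to Choquet and Deny. Let $\mu$ be a probability measure on a locally compact group $G$ and set
\begin{equation}\label{eq:op}
\cL u(x)=\int_G\big(u(xh)-u(x)\big)\,\mu(dh)\,.
\end{equation}
The measure $\mu$ is called \emph{adapted} if its support generates a dense subgroup.

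\begin{Thm}[\cite{CD60}]\label{thm:CD}
If $G$ is abelian and $\mu$ is adapted, then every bounded continuous function $u$ with $\cL u=0$ is constant.
\end{Thm}

Note that nothing is required of the regularity or of the tails of $\mu$.

Statements of this kind have a probabilistic meaning. Let $X_1,X_2,\dots$ be independent with law $\mu$, and let $S_0=e$, $S_n=X_1\cdots X_n$. We call a Borel set $K\subset G$ a \emph{trap} if there is a non-empty open set $O$ with
\[
\P(xS_n\in K\text{ for all }n\ge0)\ge\tfrac34\qquad(x\in O)\,.
\]
The following standard observation is proved in Section~\ref{sec:harm}.

\begin{Lem}\label{lem:traps}
Let $G$ be a simply connected nilpotent Lie group. If there are two disjoint traps, then there is a non-constant bounded smooth function $u$ with $\cL u=0$.
\end{Lem}

The purpose of this article is to decide whether Theorem~\ref{thm:CD} extends to nilpotent groups. The extension holds for discrete groups \cite{DM61} and for measures which have a non-singular convolution power \cite{Aze70}. Guivarc'h \cite{Gui73} proved it for measures with a finite moment of some positive order. For groups of step two no assumption is needed, see \cite{Gui73} and \cite{Joh01}; the latter paper records the general question as open. An affirmative answer for all steps was published in \cite{Rau04}. To our knowledge that proof is regarded as complete only in step two, cf.\ the discussion in \cite{BB23}. Theorem~\ref{thm:main} below contradicts the general statement of \cite{Rau04}, and our proof is therefore given in full detail. It uses nothing about nilpotent groups beyond the Baker--Campbell--Hausdorff formula.

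The measures left over by \cite{Gui73} include those with slowly varying tails, for which dilations give no information. Kassmann and Mimica \cite{KM13} met the same difficulty at small scales, in the regularity theory of jump processes of order zero. Their idea is to let the tail $L(r)$ of the jump measure define the scales. The process leaves the ball of radius $r$ after a time of order $1/L(r)$. When it does so, it overshoots the radius
\[
\varphi_a(r)=L^{-1}\big(\tfrac1aL(r)\big)
\]
with a probability of order at most $1/a$. They iterate $\varphi_a$ in place of a dilation. We carry this idea over to large scales on a nilpotent group. It turns out that the Liouville property depends on how the intrinsic time $1/L(r)$ compares with $\log r$. The latter is the amount of information that a point in a ball of radius $r$ can hold at a resolution polynomial in $1/r$.

We now fix the setting. From here on, $G$ is a connected and simply connected nilpotent Lie group of dimension $d$ and step $s$. We denote by $\dist$ a right-invariant Riemannian distance and put $|x|=\dist(x,e)$ and $B_r=\{x:|x|\le r\}$. The \emph{tail} of $\mu$ is the function
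\[
L(r)=\mu(G\setminus B_r)\,.
\]

\begin{Def}
A bounded Borel function $u\colon G\to\R$ is \emph{harmonic} if $\cL u=0$ at every point. The measure $\mu$ has the \emph{Liouville property} if all bounded continuous harmonic functions are constant.
\end{Def}

Our main result is the following.

\begin{Thm}\label{thm:main}
\begin{enumerate}
\item[(i)] Let $s\ge3$. There is a symmetric probability measure $\mu$ with $\supp\mu=G$ which admits a non-constant bounded smooth harmonic function and satisfies
\begin{equation}\label{eq:tail}
L(r)\le\frac{2(\log\log r)^8}{\log r}\qquad\text{for all large }r\,.
\end{equation}
\item[(ii)] Let $s$ be arbitrary. Every adapted probability measure with
\[
\liminf_{r\to\infty}L(r)\log r=0
\]
has the Liouville property.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor:main}
All adapted probability measures on $G$ have the Liouville property if and only if $s\le2$. If $s\ge3$ and $\beta>0$, then the condition
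\begin{equation}\label{eq:moment}
\int_G\big(\log(2+|x|)\big)^\beta\,\mu(dx)<\infty
\end{equation}
implies the Liouville property for all adapted $\mu$ if and only if $\beta\ge1$.
\end{Cor}

Some comments are in order. Part (i) applies to the four-dimensional Engel group and to the unipotent upper triangular $n\times n$ matrices for $n\ge4$. The case $s\le2$ of the corollary is the known result quoted above. Part (ii) contains the theorem of Guivarc'h for the groups considered here, and it also covers measures without a logarithmic moment. The two parts leave a gap of a power of $\log\log r$, which we do not close; see Table~\ref{tab}.

By Lemma~\ref{lem:traps}, part (i) is a consequence of the next statement.

\begin{Prop}\label{prop:traps}
Let $s\ge3$. There is a symmetric probability measure $\mu$ with $\supp\mu=G$ and \eqref{eq:tail} which has two traps $K,K'$ with $\dist(K,K')\ge2$.
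\end{Prop}

The traps are built so that a piece of the path which starts with a record jump can be read off from its endpoint. For countable groups this mechanism is due to Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV19}, see also \cite{EK23}. It requires infinite conjugacy classes, and on a nilpotent group the centre is an obstruction. There are two new points. First, in step at least three, distinct words \emph{without repeated letters} generically do not differ by a central element. Second, $\mu$ is a measure of Cantor type whose resolution is matched with the intrinsic time, so that no letter is repeated before the next scale is reached.

The text is arranged as follows. Section~\ref{sec:log} proves Theorem~\ref{thm:main}(ii). Section~\ref{sec:words} contains the algebraic part of the construction. In Section~\ref{sec:prob} we define the measure and prove Proposition~\ref{prop:traps}. Section~\ref{sec:harm} completes the proofs. Appendix~\ref{sec:app} collects elementary properties of $G$ and a table of examples.

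We identify $G$ with its Lie algebra $\R^d$ by the exponential map, so that $e=0$ and $x^{-1}=-x$. The Euclidean norm $\|\cdot\|$ is chosen to agree with the Riemannian one at $e$. Lebesgue measure, denoted by $\vol$, is left and right invariant. We constantly use $\dist(x,y)=|xy^{-1}|$, $|x^{-1}|=|x|$ and $|xy|\le|x|+|y|$.

\section{Measures with light tails}\label{sec:log}

\subsection{A lower bound for the tail}
Up to a small multiple of the intrinsic time $1/L(r)$, the walk is unlikely to make a jump longer than $r$. We show that a non-constant harmonic function forces each of these steps to leave a fixed amount of information in the endpoint.

\begin{Prop}\label{prop:lower}
Let $\mu$ be adapted and assume that the Liouville property fails. Then there is $c>0$ such that $L(r)\ge c/\log r$ for all $r\ge2$.
\end{Prop}

\begin{proof}
Let $v$ be bounded, continuous, harmonic and non-constant. The set of all $h$ with $v(xh)=v(x)$ for every $x$ is a proper closed subgroup. Hence $v(x_0h_0)\ne v(x_0)$ for some $x_0\in G$ and $h_0\in\supp\mu$. We apply property \eqref{it:smooth} of Appendix~\ref{sec:app} to $v(x_0\,\cdot)$, with a mollifier of small support, and normalise. This gives a harmonic function $u$ and $\Lambda\ge1$ with
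\[
|u|\le1\,,\qquad|u(zx)-u(x)|\le\Lambda|z|\,,\qquad b:=\int_G|u(h)-u(e)|\,\mu(dh)>0\,.
\]
Put $\eps=b/16$. Let $r\ge2$ and $n\in\N$ satisfy
\begin{equation}\label{eq:time}
nL(r)\le\eps\,.
\end{equation}
The constants below do not depend on $r$ and $n$.

In this proof only, $X_1,\dots,X_n$ are independent with law $\mu(\,\cdot\,|\,B_r)$. Let $S_j$ be their products and $\cF_j=\sigma(X_1,\dots,X_j)$. We have $|\E u(xX_1)-u(x)|\le2L(r)$ for all $x$. Together with \eqref{eq:time} this gives
\begin{equation}\label{eq:almost}
|\E u(xS_m)-u(x)|\le2\eps\quad(m\le n)\,,\qquad\E|u(X_1)-u(e)|\ge b-2\eps\,.
\end{equation}

With $C_0$ from Appendix~\ref{sec:app}, put $\delta=\eps\big(\Lambda C_0(1+nr)^{s^2}\big)^{-1}$. Let $V$ be uniformly distributed on $B_\delta$ and independent of $\cF_n$, and set $Z=VS_n$. Denote by $q_j$ the conditional density of $Z$ given $\cF_j$. These densities form a martingale. They are bounded by $1/\vol B_\delta$ and vanish outside $B_{nr+1}$. Moreover, $q_n$ is uniform on $B_\delta S_n$. By Pinsker's inequality, the martingale property and Jensen's inequality,
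\begin{align}
\frac12\sum_{j=1}^n\E\|q_j-q_{j-1}\|_{L^1}^2
&\le\sum_{j=1}^n\E\int q_j\log\frac{q_j}{q_{j-1}}
=\E\int q_n\log q_n-\int q_0\log q_0\notag\\
&\le\log\frac{\vol B_{nr+1}}{\vol B_\delta}\le C\log(nr)\,.\label{eq:entropy}
\end{align}
The last step uses property \eqref{it:vol}.

To bound the left-hand side from below, consider $F_j(z)=u(S_{j-1}^{-1}z)$. This function is $\cF_{j-1}$-measurable and $|F_j|\le1$. We have
\[
F_j(Z)=u\big(S_{j-1}^{-1}VS_{j-1}\cdot X_j\cdots X_n\big)\,.
\]
Since $|S_{j-1}|\le nr$, property \eqref{it:left} gives $|S_{j-1}^{-1}VS_{j-1}|\le\eps/\Lambda$. Thus $|F_j(Z)-u(X_j\cdots X_n)|\le\eps$, and \eqref{eq:almost} yields
\[
\Big|\int F_jq_j-u(X_j)\Big|\le3\eps\,,\qquad\Big|\int F_jq_{j-1}-u(e)\Big|\le3\eps\,.
\]
Therefore
\[
\E\|q_j-q_{j-1}\|_{L^1}\ge\E|u(X_j)-u(e)|-6\eps\ge b-8\eps=\tfrac b2\,.
\]
Now \eqref{eq:entropy} implies $nb^2/8\le C\log(nr)$, and hence $n\le C'\log r$.

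It follows that $n=\lfloor C'\log r\rfloor+1$ violates \eqref{eq:time}. This is the assertion.
\end{proof}

\subsection{Related results}
The use of entropy for Liouville theorems goes back to Avez \cite{Ave74}, Derriennic \cite{Der80}, and Kaimanovich and Vershik \cite{KV83}. In its usual form the method needs a discrete or an absolutely continuous measure of finite entropy. Above, the truncation at the intrinsic time replaces the finiteness assumption, and the small variable $V$ replaces the regularity of $\mu$. By \cite{Aze70}, regularity alone would already imply the Liouville property. In particular, all convolution powers of the measure in Theorem~\ref{thm:main}(i) are singular.

\section{Separation of words}\label{sec:words}

Let $A$ be a finite set of symbols. A \emph{simple word} is an expression $W=\alpha_1^{\sigma_1}\cdots\alpha_n^{\sigma_n}$ with $n\ge0$, signs $\sigma_i\in\{-1,1\}$ and pairwise distinct symbols $\alpha_i\in A$. For $\bx=(x_\alpha)\in G^A$ we put $W(\bx)=x_{\alpha_1}^{\sigma_1}\cdots x_{\alpha_n}^{\sigma_n}$. Setting $x_\alpha=e$ has the effect of deleting $\alpha$ from the word.

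\begin{Lem}\label{lem:words}
Let $W,W'$ be simple words and $D(\bx)=W(\bx)W'(\bx)^{-1}$.
\begin{enumerate}
\item[(a)] The coordinates of $D$ are polynomials of degree at most $s$. Their non-zero coefficients have modulus at least $c_0$, where $c_0>0$ depends only on $G$ and the coordinates.
\item[(b)] Let $s\ge3$ and $W\ne W'$, and let $W$ be at least as long as $W'$. If $\beta$ is the first symbol of $W$, then $D$ depends on $x_\beta$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) The degree bound is property \eqref{it:poly}. A monomial thus involves at most $s$ symbols, and its coefficient does not change if all other symbols are deleted. Up to renaming, there are finitely many pairs of simple words in $s$ symbols. So all coefficients belong to one finite set.

(b) Write $W=\beta^\sigma V$ and assume that $D$ does not depend on $x_\beta$. Deleting all symbols except $\beta$ shows that $\beta$ occurs in $W'$ with the same sign. Thus $W'=V_1\beta^\sigma V_2$, and $\beta$ does not occur in $V,V_1,V_2$. With $y=x_\beta^\sigma$ we have
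\[
D(\bx)=y\,V(\bx)V_2(\bx)^{-1}\,y^{-1}\,V_1(\bx)^{-1}\,.
\]
This does not depend on $y$. Hence $V(\bx)V_2(\bx)^{-1}$ is central for every $\bx$.

Delete all symbols except one, say $\alpha$. Then $x_\alpha^k$ is central for every $x_\alpha$, where $k$ is the difference of the exponents of $\alpha$ in $V$ and $V_2$. Since $x_\alpha^k=kx_\alpha$ and $G$ is not abelian, $k=0$. So $V$ and $V_2$ contain the same symbols with the same signs.

Suppose that two symbols occur in $V$ and $V_2$ in opposite orders. Deleting the others shows that $ghg^{-1}h^{-1}$ is central for all $g,h\in G$, which contradicts $s\ge3$. Therefore $V=V_2$ and $W'=V_1W$. Comparing lengths we find $W'=W$, a contradiction.
\end{proof}

The next lemma is a standard estimate for small values of polynomials. We need it with constants that do not depend on the number of variables.

\begin{Lem}\label{lem:small}
Let $Q$ be a non-zero real polynomial in $t_1,\dots,t_n$ whose leading term in the lexicographic order is $at^\gamma$. Let $U$ be uniformly distributed on $[-1,1]^n$. Then
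\[
\P\big(|Q(U)|<|a|\eta^{|\gamma|}\big)\le|\gamma|\,\eta\qquad(0<\eta<1)\,.
\]
\end{Lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $Q_1(t_2,\dots,t_n)$ be the coefficient of $t_1^{\gamma_1}$ in $Q$. Its leading term is $at_2^{\gamma_2}\cdots t_n^{\gamma_n}$. Hence $|Q_1|\ge|a|\eta^{|\gamma|-\gamma_1}$ outside an event of probability at most $(|\gamma|-\gamma_1)\eta$. Fix $U_2,\dots,U_n$ with this property. Then $|Q(U)|=|Q_1|\prod_{i=1}^{\gamma_1}|U_1-z_i|$ with complex numbers $z_i$, and $\P(|U_1-z_i|<\eta)\le\eta$ for each $i$.
\end{proof}

Now let some of the symbols in $A$ be declared \emph{long}, and let $N\in\N$. We call a simple word \emph{admissible} if it has length at most $N$ and either is empty or begins with a long symbol.

\begin{Prop}\label{prop:sep}
Let $s\ge3$, $0<\eps\le1\le R$, and $c_\alpha\in G$ for $\alpha\in A$. Put $\lambda_\alpha=R$ if $\alpha$ is long and $\lambda_\alpha=\eps$ otherwise. Then there are points $x_\alpha\in c_\alpha+[-\lambda_\alpha,\lambda_\alpha]^d$ such that
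\[
\|W(\bx)W'(\bx)^{-1}\|\ge c_0\,R\,\eps^{s-1}\eta^s\,,\qquad\eta=\frac1{2s}\,(2\#A+1)^{-2N}\,,
\]
for all admissible words $W\ne W'$.
\end{Prop}

\begin{proof}
Put $x_\alpha=c_\alpha+\lambda_\alpha U_\alpha$, where the $U_\alpha$ are independent and uniform on $[-1,1]^d$. Fix admissible words $W\ne W'$. Exchanging them replaces $D$ by $-D$, so we may assume that $W$ is at least as long as $W'$. Its first symbol $\beta$ is long.

By Lemma~\ref{lem:words}(b), some coordinate $Q$ of $D$ has positive degree in some coordinate of $x_\beta$. Order the variables so that this one comes first. The lexicographically leading term $a\bx^\gamma$ of $Q$ then contains it. By Lemma~\ref{lem:words}(a), $|a|\ge c_0$ and $|\gamma|\le s$.

A translation of the variables does not change the leading term. As a polynomial in $U$, the function $Q$ therefore has leading term $a\lambda^\gamma U^\gamma$, and $\lambda^\gamma\ge R\eps^{s-1}$. By Lemma~\ref{lem:small}, the asserted inequality fails for this pair with probability at most $s\eta$. There are at most $(2\#A+1)^{2N}$ pairs. So all inequalities hold simultaneously with probability at least $1/2$.
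\end{proof}

\section{Probabilistic estimates}\label{sec:prob}

In this section $s\ge3$. Constants, and the meaning of ``large $j$'', depend only on $G$ and the chosen norm.

\subsection{The measure}
For $j\ge1$ define
\begin{gather*}
\ell_j=(j!)^{-2},\qquad N_j=((j+2)!)^2,\qquad m_j=N_j^3,\\
R_j=\exp\big(((j+4)!)^2\big),\qquad\eps_j=R_j^{-1/(2s)}.
\end{gather*}
Jumps of level $j$ will have size at most of order $R_j$, and $\ell_j$ will be the probability of a level at least $j$. Passing to the next level thus corresponds to the map $\varphi_a$ with $a=\ell_j/\ell_{j+1}=(j+1)^2$. In \cite{KM13} the ratio $a$ is a large constant. Here it grows, so that the overshoot probabilities $1/a$ are summable. The number $N_j$ is slightly larger than the intrinsic time $1/\ell_{j+1}$.

The alphabet of stage $j$ is
\[
A_j=\big\{(k;\omega_k,\dots,\omega_j):\ 1\le k\le j,\ \omega_i\in\{1,\dots,m_i\}\big\}\,.
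\]
Its long symbols are those of the form $(j;\omega_j)$ with $\omega_j\ge2$. Admissible words of stage $j$ are defined with $A=A_j$ and $N=N_j$.

We have $\#A_j\le jm_j^j$, and hence $\log(2\#A_j+1)=O(j^2\log j)$. Since $\log R_j=(j+3)^2(j+4)^2N_j$, it follows that
\begin{equation}\label{eq:growth}
N_j\log(2\#A_j+1)=o(\log R_j)\,,\qquad\log R_j=o(\log R_{j+1})\,.
\end{equation}

Fix a dense sequence $(z_j)$ in $G$ with $\|z_j\|\le j$. We choose points $x_\alpha$, $\alpha\in A_j$, by recursion on $j$. At stage $j$ we apply Proposition~\ref{prop:sep} with $R=R_j$, $\eps=\eps_j$ and the centres
\[
c_\alpha=\begin{cases}
0&\text{if $\alpha$ is long},\\
z_j&\text{if }\alpha=(j;1),\\
x_{(k;\omega_k,\dots,\omega_{j-1})}&\text{if }\alpha=(k;\omega_k,\dots,\omega_j),\ k<j\,.
\end{cases}
\]
We write $[W]$ for the value of a word $W$ at these points.

By \eqref{eq:growth}, the lower bound in Proposition~\ref{prop:sep} is at least $R_j^{1/3}$ for large $j$. Property \eqref{it:norm} and \eqref{eq:growth} then give, for large $j$ and admissible words $W\ne W'$ of stage $j$,
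\begin{equation}\label{eq:sep}
\dist([W],[W'])\ge R_j^{1/(4s)}\ge16R_{j-1}^2+3\,.
\end{equation}

For $k\ge1$ and $\omega\in\prod_{i\ge1}\{1,\dots,m_i\}$ the limit
\[
x(k,\omega)=\lim_{j\to\infty}x_{(k;\omega_k,\dots,\omega_j)}
\]
exists, because consecutive terms differ by at most $\sqrt d\,\eps_{j+1}$. There is a constant $C_1\ge1$ such that for all $j\ge k$
\begin{equation}\label{eq:approx}
\begin{gathered}
\|x(k,\omega)-x_{(k;\omega_k,\dots,\omega_j)}\|\le C_1\eps_{j+1}\,,\\
\|x(k,\omega)\|\le C_1R_k\,,\qquad\|x_{(k;\omega_k,\dots,\omega_j)}\|\le C_1R_k\,.
\end{gathered}
\end{equation}

Let the \emph{level} $\kappa$, the \emph{digits} $\omega_1,\omega_2,\dots$ and the \emph{sign} $\sigma$ be independent random variables. We take $\P(\kappa\ge j)=\ell_j$, $\omega_j$ uniform on $\{1,\dots,m_j\}$, and $\sigma$ uniform on $\{-1,1\}$. Define $\mu$ as the law of $x(\kappa,\omega)^\sigma$.

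\begin{Lem}\label{lem:mu}
The measure $\mu$ is symmetric, has support $G$ and satisfies \eqref{eq:tail}.
\end{Lem}

\begin{proof}
Symmetry is clear. On the event $\{\kappa=j,\ \omega_j=1,\ \sigma=1\}$, which has positive probability, the point $x(\kappa,\omega)^\sigma$ lies within Euclidean distance $\sqrt d\,\eps_j+C_1\eps_{j+1}$ of $z_j$. This distance tends to zero, and every tail of the sequence $(z_j)$ is dense. Hence $\supp\mu=G$.

Let $C_1R_{j-1}\le r<C_1R_j$. By \eqref{eq:approx} and $|x|\le\|x\|$,
\[
L(r)\le\P(\kappa\ge j)=\ell_j\le\frac{(j+4)^8}{\log R_j}\,.
\]
For large $j$ we have $\log r\le2\log R_j$ and $\log\log r\ge2\log((j+3)!)\ge j+4$. This proves \eqref{eq:tail}.
\end{proof}

\subsection{Exit times and traps}
We realise the steps of the walk as $X_n=x(\kappa_n,\omega^n)^{\sigma_n}$, with independent copies $(\kappa_n,\omega^n,\sigma_n)$ of $(\kappa,\omega,\sigma)$. Put
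\[
T_j=\min\{n\ge1:\kappa_n\ge j\}\,.
\]
Let $E_j$ be the event that the following three conditions hold:
\begin{align}
&T_{j+1}\le N_j\,,\tag{$H_1$}\label{H1}\\
&\kappa_{T_j}=j\,,\tag{$H_2$}\label{H2}\\
&\text{the digits }\omega^1_j,\dots,\omega^{N_j}_j\text{ are pairwise distinct and different from }1\,.\tag{$H_3$}\label{H3}
\end{align}
The estimates for \eqref{H1} and \eqref{H2} below are discrete counterparts of the exit time and overshoot estimates in \cite[Section 3]{KM13}.

\begin{Lem}\label{lem:exit}
$\P(E_j^c)\le e^{-(j+2)^2}+(j+1)^{-2}+N_j^{-1}$ for all $j\ge1$.
\end{Lem}

\begin{proof}
We have $\P(T_{j+1}>N_j)=(1-\ell_{j+1})^{N_j}\le e^{-(j+2)^2}$. The level $\kappa_{T_j}$ has the law of $\kappa$ conditioned on $\kappa\ge j$. So \eqref{H2} fails with probability $\ell_{j+1}/\ell_j=(j+1)^{-2}$. Finally, \eqref{H3} fails with probability at most $\big(\binom{N_j}2+N_j\big)/m_j\le N_j^{-1}$.
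\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:traps}]
In view of Lemma~\ref{lem:mu}, it remains to construct the traps. By Lemma~\ref{lem:exit} and \eqref{eq:growth} we can fix $J\ge3$ so large that the event $E=\bigcap_{j\ge J-1}E_j$ has probability at least $3/4$, and such that for all $j\ge J-1$ we have \eqref{eq:sep} and
\begin{gather}
C_1N_jR_j\le R_j^2\,,\qquad8R_{j-1}^2+R_j^2+1\le8R_j^2\,,\label{eq:J1}\\
N_j\cdot C_0(1+8R_j^2)^{s^2}\cdot C_0(1+2C_1R_j)^s\,C_1\eps_{j+1}\le2^{-j}\,.\label{eq:J2}
\end{gather}
By \eqref{eq:approx} and \eqref{eq:J1}, every admissible word of stage $j\ge J$ satisfies $|[W]|\le R_j^2$.

\emph{Step 1: The sets.} Put $\rho=R_{J-1}^2$ and
\[
K_J=B_{2\rho}\,,\qquad K_J'=\{x:3\rho\le|x|\le7\rho\}\,.
\]
For $j\ge J$, let $K_{j+1}$ be the closed $2^{-j}$-neighbourhood of $\bigcup_WK_j[W]$, where $W$ runs through the admissible words of stage $j$. Define $K'_{j+1}$ from $K'_j$ in the same way. The empty word is admissible, so both sequences of compact sets are increasing. By \eqref{eq:J1} and induction,
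\begin{equation}\label{eq:size}
K_j\cup K_j'\subset B_{8R_{j-1}^2}\,.
\end{equation}
We set $K=\bigcup_jK_j$ and $K'=\bigcup_jK_j'$.

\emph{Step 2: The sets are separated.} Let $\Delta_j=\dist(K_j,K_j')$, so that $\Delta_J\ge\rho\ge3$. Take $p\in K_j$, $p'\in K'_j$ and admissible words $W,W'$ of stage $j$. If $W=W'$, right invariance gives
\[
\dist(p[W],p'[W'])=\dist(p,p')\ge\Delta_j\,.
\]
If $W\ne W'$, we use $\dist(p[W],[W])=|p|$ together with \eqref{eq:sep} and \eqref{eq:size}:
\[
\dist(p[W],p'[W'])\ge\dist([W],[W'])-|p|-|p'|\ge3\,.
\]
Hence $\Delta_{j+1}\ge\min\{\Delta_j,3\}-2^{1-j}$. It follows that $\Delta_j\ge3-2^{2-J}\ge2$ for all $j\ge J$. Since the sequences are increasing, $\dist(K,K')\ge2$.

\emph{Step 3: The sets are traps.} Let $|x|<\rho$. We claim that on $E$, for every $j\ge J$,
\begin{equation}\label{eq:ind}
xS_n\in K_j\qquad\text{for }0\le n<T_j\,.
\end{equation}
For $n<T_J\le N_{J-1}$, all steps up to time $n$ have level at most $J-1$. Thus $|S_n|\le C_1N_{J-1}R_{J-1}\le\rho$, which proves \eqref{eq:ind} for $j=J$.

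Assume \eqref{eq:ind} for some $j\ge J$. Since $K_j\subset K_{j+1}$, we need only consider $T_j\le n<T_{j+1}$. Write $T=T_j$ and $p=xS_{T-1}\in K_j$. For $T\le i\le n$ we have $\kappa_i\le j$, and we can define
\[
\alpha_i=(\kappa_i;\omega^i_{\kappa_i},\dots,\omega^i_j)\in A_j\,,\qquad y_i=x_{\alpha_i}^{\sigma_i}\,.
\]
By \eqref{H1}, $n\le N_j$. By \eqref{H3}, the symbols $\alpha_i$ are pairwise distinct. By \eqref{H2} and \eqref{H3}, $\alpha_T$ is long. So $W=\alpha_T^{\sigma_T}\cdots\alpha_n^{\sigma_n}$ is an admissible word of stage $j$.

From \eqref{eq:approx} and property \eqref{it:eucl} we obtain
\[
\dist(X_i,y_i)\le C_0(1+2C_1R_j)^s\,C_1\eps_{j+1}\,.
\]
The points $g_i=p\,y_T\cdots y_{i-1}$ satisfy $|g_i|\le8R_j^2$ by \eqref{eq:size} and \eqref{eq:J1}. We now replace $X_T,\dots,X_n$ by $y_T,\dots,y_n$, one at a time and from the left. Right invariance, property \eqref{it:left} and \eqref{eq:J2} give
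\[
\dist(xS_n,p[W])\le\sum_{i=T}^n\dist(g_iX_i,g_iy_i)\le2^{-j}\,.
\]
Hence $xS_n\in K_{j+1}$, and \eqref{eq:ind} is proved.

By \eqref{H2}, the times $T_j$ are strictly increasing on $E$. Thus $xS_n\in K$ for all $n$ on $E$, and $K$ is a trap. If instead $4\rho<|x|<6\rho$, then $xS_n\in K_J'$ for $n<T_J$. The same induction shows that $xS_n\in K'$ for all $n$ on $E$. So $K'$ is a trap as well.
\end{proof}

\section{Bounded harmonic functions}\label{sec:harm}

\begin{proof}[Proof of Lemma~\ref{lem:traps}]
Let $K,K'$ be disjoint traps with corresponding open sets $O,O'$. Define
\[
v(x)=\P(xS_n\in K\text{ for all sufficiently large }n)\,.
\]
This is a Borel function with values in $[0,1]$. Conditioning on $X_1$ shows that it is harmonic. We have $v\ge3/4$ on $O$. Since $K\cap K'=\emptyset$, we also have $v\le1/4$ on $O'$.

Fix $x\in O$ and $x'\in O'$. Choose a smooth probability density $\phi$ with compact support such that $(\supp\phi)x\subset O$ and $(\supp\phi)x'\subset O'$. The function $u=v_\phi$ from property \eqref{it:smooth} is bounded, smooth and harmonic. It satisfies $u(x)\ge3/4$ and $u(x')\le1/4$.
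\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from Proposition~\ref{prop:traps} and Lemma~\ref{lem:traps}. Part (ii) is the contrapositive of Proposition~\ref{prop:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
On a locally compact nilpotent group of step at most two, every adapted probability measure has the Liouville property \cite{Joh01}. For $s\ge3$, Theorem~\ref{thm:main}(i) provides an adapted measure without it.

If \eqref{eq:moment} holds with $\beta\ge1$, then
\[
L(r)\log r\le\int_{G\setminus B_r}\log|x|\,\mu(dx)\to0\qquad(r\to\infty)\,,
\]
and Theorem~\ref{thm:main}(ii) applies. On the other hand, \eqref{eq:tail} implies
\[
\mu\big(\{x:\log(2+|x|)>t\}\big)\le Ct^{-1}(\log t)^8\qquad\text{for large }t\,.
\]
So the measure in Theorem~\ref{thm:main}(i) satisfies \eqref{eq:moment} for every $\beta<1$.
\end{proof}

\appendix
\section{Geometry of nilpotent groups}\label{sec:app}

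We list the standard facts used above, with short proofs. The constant $C_0\ge1$ depends only on $G$ and the chosen norm.

\begin{enumerate}
\item\label{it:poly} For every $n$, the product $x_1\cdots x_n$ is a polynomial of degree at most $s$ in the coordinates of the factors. This is the Baker--Campbell--Hausdorff formula. The coefficients belong to a finite set which does not depend on $n$, because a monomial involves at most $s$ factors and the others may be set equal to $e$.

\item\label{it:norm} $|x|\le\|x\|\le C_0(1+|x|)^s$. The curve $t\mapsto tx$, $0\le t\le1$, has length $\|x\|$, which gives the first inequality. Cutting a minimising geodesic into pieces shows that $x$ is a product of $n\le|x|+1$ elements of the compact set $B_1$. By \eqref{it:poly}, each coordinate of this product is a sum of at most $(nd+1)^s$ bounded terms.

\item\label{it:left} $\dist(gx,gy)\le C_0(1+|g|)^{s^2}\dist(x,y)$. The left-hand side equals $|g(xy^{-1})g^{-1}|$. Conjugation by $g$ multiplies lengths of curves by at most $\|\Ad g\|$. Moreover, $\Ad g=e^{\operatorname{ad}g}$ is a polynomial in $g$ of degree less than $s$. Now use \eqref{it:norm}.

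\item\label{it:eucl} $\dist(x,y)\le C_0(1+\|x\|+\|y\|)^s\|x-y\|$. Indeed, $\dist(x,y)\le\|xy^{-1}\|$, and $xy^{-1}$ is a polynomial of degree at most $s$ which vanishes for $x=y$.

\item\label{it:vol} $C_0^{-1}r^d\le\vol B_r\le C_0(1+r)^{sd}$. This follows from \eqref{it:norm} after enlarging $C_0$.

\item\label{it:smooth} Let $v$ be a bounded harmonic function and $\phi$ a smooth probability density with compact support. Then
\[
v_\phi(x)=\int_G\phi(g)v(gx)\,dg=\int_G\phi(gx^{-1})v(g)\,dg
\]
is bounded and smooth, and it is harmonic by Fubini's theorem. Furthermore,
\[
|v_\phi(zx)-v_\phi(x)|\le\|v\|_\infty\int_G|\phi(gz^{-1})-\phi(g)|\,dg\le C_\phi\|v\|_\infty|z|\,.
\]
The last bound follows from the smoothness of $\phi$ if $|z|\le1$, and it is trivial otherwise. If $v$ is continuous, then $v_\phi\to v$ pointwise as $\supp\phi$ shrinks to $e$.
\end{enumerate}

Table~\ref{tab} shows six tail profiles together with their intrinsic scales. The last column says whether, on a group of step at least three, every adapted measure whose tail is eventually bounded by the profile has the Liouville property. Only the first row belongs to the range in which $\varphi_a$ is a dilation. The third profile allows an infinite logarithmic moment.

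\begin{table}[ht]
\caption{Tail profiles and intrinsic scales, $a>1$.}\label{tab}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{clll}
\toprule
No. & profile & $\varphi_a(r)$ & Liouville property\\
\midrule
1 & $r^{-\beta}$, $\beta>0$ & $a^{1/\beta}r$ & yes, \cite{Gui73}\\
2 & $(\log r)^{-\beta}$, $\beta>1$ & $r^{a^{1/\beta}}$ & yes, Theorem~\ref{thm:main}(ii)\\
3 & $(\log r\,\log\log r)^{-1}$ & $r^{a+o(1)}$ & yes, Theorem~\ref{thm:main}(ii)\\
4 & $(\log r)^{-1}$ & $r^a$ & not decided here\\
5 & $2(\log\log r)^8(\log r)^{-1}$ & $r^{a+o(1)}$ & no, Theorem~\ref{thm:main}(i)\\
6 & $(\log r)^{-\beta}$, $0<\beta<1$ & $r^{a^{1/\beta}}$ & no, Theorem~\ref{thm:main}(i)\\
\bottomrule
\end{tabular}
\end{table}

\end{document}
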